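\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\inr}[2]{\langle #1, #2 \rangle}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Lipschitz push-forwards of square-Dini densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a probability density on the cube can be pushed onto Lebesgue
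measure by a Lipschitz map whenever the square of its modulus of continuity
satisfies Dini's condition. The exponent two is optimal: for the modulus
$(\log \frac 1t)^{-\alpha}$, such a map always exists if and only if
$\alpha > \frac 12$. The map is built from a many-sheeted covering and a heat flow.
\end{abstract}

\section{Introduction}

Moser~\cite{Moser} showed that two smooth volume forms of equal mass on a closed
connected manifold differ by a diffeomorphism, and Dacorogna and Moser~\cite{DM}
obtained a similar result for H\"older densities on domains. We are interested
in how much regularity is needed for the change of variables to be Lipschitz.
Throughout, $I = [0,1]^d$ with $d \ge 2$. Given a probability density $\rho$ on
$I$, we look for a Lipschitz map $f: I \to I$ solving the push-forward equation
\begin{equation}\label{eq:push}
    f_\# (\rho \, dx) = dx.
\end{equation}
(That is, $\int_{f^{-1}(A)} \rho \, dx$ should equal the volume $|A|$ for every
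Borel set $A \subset I$. We do not require $f$ to be injective.)

By a \emph{modulus} we mean a continuous, concave, increasing function
$\omega: [0,\infty) \to [0,\infty)$ that vanishes only at zero. We write
$C^\omega$ for the Banach space of functions on $I$ satisfying
$|\rho(x) - \rho(y)| \le C \omega(|x-y|)$ for some $C$. The dyadic construction of
Rivi\`ere and Ye~\cite{RY} (see also~\cite{Dymond}) multiplies the Lipschitz
constant by $1 + O(\omega(2^{-k}))$ at the $k$th scale. It therefore succeeds
under Dini's condition:

\begin{theorem}\label{thm:dini}
    If $\int_0^1 \frac{\omega(t)}{t} \, dt < \infty$, then~\eqref{eq:push} has a
    Lipschitz solution for every positive probability density $\rho \in C^\omega$.
\end{theorem}

Some hypothesis of this kind is needed. Burago and Kleiner~\cite{BK} and
McMullen~\cite{McMullen} constructed densities, bounded above and below, that are
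not Jacobians of bi-Lipschitz maps. Non-injective maps are harder to rule out,
since oscillations of $\rho$ at different preimages of a point may cancel. Dymond,
Kalu\v{z}a and Kopeck\'a~\cite{DKK} overcame this difficulty, and used the result
to answer Feige's question on Lipschitz bijections from lattice sets onto grids.

\begin{theorem}\label{thm:dkk}
    There is a continuous, positive probability density on $I$ for
    which~\eqref{eq:push} has no Lipschitz solution.
\end{theorem}

These two theorems leave open the problem of locating the threshold between
continuity and Dini continuity. Our main result is that Dini's condition can be
replaced by its square.

\begin{theorem}\label{thm:main}
    Suppose that
    \[
        \int_0^1 \frac{\omega(t)^2}{t} \, dt < \infty.
    \]
    Then~\eqref{eq:push} has a Lipschitz solution for every probability density
    $\rho \in C^\omega$.
\end{theorem}

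Here $\rho$ is allowed to vanish. We also prove a quantitative form of
Theorem~\ref{thm:dkk}, which matches Theorem~\ref{thm:main} up to an iterated
logarithm.

\begin{theorem}\label{thm:sharp}
    Suppose that
    \[
        \int_0^{1/100} \frac{\omega(t)^2}{t \log\log(1/t)} \, dt = \infty.
    \]
    Then there is a positive probability density $\rho \in C^\omega$ for
    which~\eqref{eq:push} has no Lipschitz solution.
\end{theorem}

Together, they settle the problem on the logarithmic scale, including the endpoint.

\begin{corollary}\label{cor:log}
    Let $\alpha > 0$, and let $\omega(t) = (\log \frac 1t)^{-\alpha}$ for small $t$.
    Then~\eqref{eq:push} has a Lipschitz solution for every probability density in
    $C^\omega$ if and only if $\alpha > \frac 12$.
\end{corollary}

As far as we know, only the range $\alpha > 1$ had been decided before. It was
observed in~\cite[Remark 4.3]{DKK} that a fold can cancel the oscillations of a
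density designed for that purpose. In Theorem~\ref{thm:main}, no relation between
different parts of $\rho$ is assumed.

The proof of Theorem~\ref{thm:main} corrects $\rho$ one scale at a time. Each
correction is shared among the sheets of a covering map, in such a way that its
first-order effect on the distortion can be summed by parts. The idea of choosing
increments that have only a second-order effect on a norm comes from Uchiyama's
construction of the Fefferman--Stein decomposition~\cite{Uchiyama}, and also
appears in the work of Nash~\cite{Nash}. The remaining error is removed by the
heat-flow map of Otto and Villani~\cite{OV} and Kim and Milman~\cite{KM}, using
Neeman's observation~\cite{Neeman} that an integrable Hessian bound along the flow
is enough to make this map Lipschitz. The proof of Theorem~\ref{thm:sharp} is a
quantitative version of the stretching argument of~\cite{BK,McMullen}, which was
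extended to sums of Jacobians in~\cite{DKK} and by Tak\'a\v{c}~\cite{Takac}.

\section{A heat-flow criterion}\label{sec:heat}

It will be convenient to work on the torus $\T = \R^d/(2\Z)^d$, and to identify
functions on $\T$ with periodic functions on $\R^d$. Consider the group of diagonal
matrices $R$ with entries $\pm 1$. We call a function $h$ on $\T$ \emph{even} if
$h(Rz) = h(z)$ for all such $R$, and we call a map or vector field $F$ \emph{odd}
if $F(Rz) = RF(z)$ for all such $R$.

Let $\pi: \T \to I$ be the 1-Lipschitz map given by $\pi(z) = (|z_1|, \dots, |z_d|)$
on $[-1,1]^d$, and extend $\rho$ to the even function $\rho \circ \pi$, which we
still call $\rho$. It has mean one. To prove Theorem~\ref{thm:main}, it suffices to
find an odd Lipschitz map $F: \T \to \T$ with $F_\#(\rho\,dx) = dx$. Indeed,
$\pi \circ F$ is then invariant under reflections, so each of the $2^d$ reflected
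copies of $I$ contributes equally to $(\pi \circ F)_\#(\rho\,dx) = 2^d\, dx$.
Hence $f = \pi \circ F|_I$ solves~\eqref{eq:push}.

For an integer $m \ge 1$, let $\Gamma_m = (\frac 2m \Z)^d / (2\Z)^d$. The odd map
$z \mapsto mz$ pushes $p\,dx$ onto $\sigma\,dx$, where
\begin{equation}\label{eq:cover}
    \sigma(mz) = m^{-d} \sum_{\tau \in \Gamma_m} p(z + \tau).
\end{equation}
This operation preserves evenness and the modulus of continuity. For $p = \rho$,
the right hand side is a Riemann sum that converges uniformly to one as
$m \to \infty$. After applying such a map and multiplying $\omega$ by a constant,
we may therefore assume that
\begin{equation}\label{eq:normalized}
    \tfrac 12 \le \rho \le \tfrac 32
    \qquad \text{and} \qquad
    |\rho(x) - \rho(y)| \le \omega(|x-y|) \quad \text{for all } x, y \in \R^d.
\end{equation}

We will not need to reach the uniform measure exactly. It is enough to reach a
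density covered by the next lemma, which is a periodic version of the criterion
in~\cite{Neeman}.

\begin{lemma}\label{lem:heat}
    Let $\sigma$ be a continuous, positive, even function on $\T$ with mean one. If
    \[
        \int_0^1 \|D^2 e^{t\Delta} \sigma\|_\infty \, dt < \infty,
    \]
    then there is an odd Lipschitz map pushing $\sigma\,dx$ onto $dx$.
\end{lemma}

\begin{proof}
    Let $h_t = e^{t\Delta}\sigma$ and $v_t = -\nabla \log h_t$. Since $h_t$ lies between
    $\min \sigma$ and $\max \sigma$, Landau's inequality
    $\|\nabla h\|_\infty^2 \le 4 \|h\|_\infty \|D^2 h\|_\infty$ gives
    $\|D v_t\|_\infty \le C \|D^2 h_t\|_\infty$. The right hand side decays
    exponentially as $t \to \infty$, and so
    \[
        L = \exp\left( \int_0^\infty \|D v_t\|_\infty \, dt \right) < \infty.
    \]
    Let $T_\epsilon$ be the flow of $v_t$ from time $\epsilon$ to time $1/\epsilon$. It
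    is odd because $v_t$ is, and it is $L$-Lipschitz by Gronwall's inequality. Since
    $\partial_t h_t + \Div(h_t v_t) = 0$, it pushes $h_\epsilon\,dx$ onto
    $h_{1/\epsilon}\,dx$. As $\epsilon \to 0$, these two densities converge uniformly to
    $\sigma$ and $1$. Any uniform subsequential limit of $T_\epsilon$ has the
    required properties.
\end{proof}

Our errors will be divergences of vector fields $W$ satisfying
$\|W\|_\infty \le b r$ and $\|D^2 W\|_\infty \le b/r$ for some $b, r > 0$. For such
a field, the usual heat kernel bounds give
\begin{equation}\label{eq:one-scale}
    \int_0^\infty \|D^2 e^{t\Delta} \Div W\|_\infty \, dt
    \le C \int_0^\infty \min\left\{ \frac{b}{r t^{1/2}}, \frac{br}{t^{3/2}} \right\} dt
    = 4Cb,
\end{equation}
where $C$ depends only on $d$.

\section{Sharing a correction among the sheets}\label{sec:algebra}

At every scale we will have to satisfy two linear conditions. One removes the
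oscillation of the density, and the other controls the distortion. This section
contains the linear algebra that lets us do both.

Let $\Sym$ be the space of symmetric $d \times d$ matrices, and write
$\sym X = \frac 12 (X + X^T)$. For matrices, $|\cdot|$ and $\inr{\cdot}{\cdot}$
denote the Hilbert--Schmidt norm and inner product.

\begin{definition}
    Given a finite set $\Gamma$ and $\Lambda \ge 1$, let $\cK(\Lambda)$ be the set of
    families $(G, B) = (G_\tau, B_\tau)_{\tau \in \Gamma}$ of matrices in $\Sym$ such that
    $|G_\tau|, |B_\tau| \le \Lambda$, and such that every $S \in \Sym$ can be written as
    $\sum_\tau c_\tau G_\tau$ with $\sum_\tau |c_\tau| \le \Lambda |S|$.
\end{definition}

Note that no non-degeneracy is assumed of $B$.

\begin{lemma}\label{lem:algebra}
    There are a constant $C = C(d, |\Gamma|, \Lambda)$ and a $C$-Lipschitz function
    $\lambda: \cK(\Lambda) \to [-C, C]$ with the following property. For every
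    $(G,B) \in \cK(\Lambda)$ and $E \in \Sym$, there are $d \times d$ matrices $X_\tau$
    with $|X_\tau| \le C|E|$ and
    \begin{equation}\label{eq:two-conditions}
        \sym \sum_\tau G_\tau X_\tau = E,
        \qquad
        \sym \sum_\tau B_\tau X_\tau = \lambda(G,B) E.
    \end{equation}
    Moreover, $X$ may be chosen as a Borel function of $(G,B,E)$. If the indices are
    permuted, or all the data are conjugated by one orthogonal matrix, then $\lambda$
    is unchanged and $X$ is transformed in the same way as the data.
\end{lemma}

\begin{proof}
    For $H, K \in \Sym$, set $M_\tau = G_\tau H + B_\tau K$ and $N = \max_\tau |M_\tau|$.
    We will define $\lambda$ so that
    \begin{equation}\label{eq:dual}
        |H + \lambda K| \le C N \qquad \text{for all } H, K \in \Sym,
    \end{equation}
    and then argue by duality.

    For $\mu \in \R$, let
    \[
        \epsilon(\mu) = \min_{K \in \Sym,\ |K| = 1} \ \max_\tau |(B_\tau - \mu G_\tau) K|.
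    \]
    If $K$ and $K'$ are minimizers for $\mu$ and $\mu'$, then
    \[
        (\mu' - \mu) K' G_\tau K = K' (B_\tau - \mu G_\tau) K - K' (B_\tau - \mu' G_\tau) K
    \]
    has norm at most $\epsilon(\mu) + \epsilon(\mu')$. Let $v$ and $v'$ be unit
    eigenvectors of $K$ and $K'$ whose eigenvalues are at least $d^{-1/2}$ in absolute
    value. Then $S = v v'^T + v' v^T$ satisfies $|S| \le 2$ and
    $|\inr{v'}{K' S K v}| \ge 1/d$. Expanding $S$ in terms of the $G_\tau$ gives
    \begin{equation}\label{eq:unique}
        |\mu - \mu'| \le C_1 (\epsilon(\mu) + \epsilon(\mu')), \qquad C_1 = 2 d \Lambda.
    \end{equation}
    Now define
    \[
        \lambda = \inf_{\mu \in \R} \{ \mu + 2 C_1 \epsilon(\mu) \}.
    \]
    By~\eqref{eq:unique},
    \begin{equation}\label{eq:lambda}
        |\lambda - \mu| \le 2 C_1 \epsilon(\mu) \qquad \text{for every } \mu \in \R.
    \end{equation}
    Since $\epsilon(0) \le \Lambda$, it follows that $|\lambda| \le 2 C_1 \Lambda$.
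    Also,~\eqref{eq:unique} implies that
    $\mu + 2C_1 \epsilon(\mu) \ge |\mu| - 2 C_1 \Lambda$, so the infimum may be
    restricted to $|\mu| \le 4 C_1 \Lambda$. For these $\mu$, the quantities
    $\epsilon(\mu)$ are uniformly Lipschitz in $(G,B)$. Hence $\lambda$ is Lipschitz.

    We turn to~\eqref{eq:dual}. If $K = 0$, it follows by expanding $\Id$ in terms of
    the $G_\tau$. Otherwise we may assume that $|K| = 1$. Take a unit vector $v$ with
    $Kv = \kappa v$ and $|\kappa| \ge d^{-1/2}$, and choose $\mu$ so that
    $H' = H + \mu K$ satisfies $\inr{H'v}{v} = 0$. Consider the linear map
    \[
        T(S) = K S H' - H' S K = K S H - H S K.
    \]
    Since $B_\tau$ is symmetric, $T(G_\tau) = K M_\tau - M_\tau^T K$. Therefore
    $|T(S)| \le 2 \Lambda N |S|$ for all $S \in \Sym$. For any unit vector $w$,
    \begin{align*}
        T(v v^T) v &= -\kappa H' v, \\
        T(v w^T + w v^T) v &= \kappa \big( \inr{w}{H'v} v - \inr{w}{v} H' v - H' w \big).
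    \end{align*}
    The first line gives $|H'v| \le CN$, and then the second gives $|H'| \le CN$. Since
    $(B_\tau - \mu G_\tau) K = M_\tau - G_\tau H'$, we also have $\epsilon(\mu) \le CN$.
    By~\eqref{eq:lambda}, $|H + \lambda K| \le |H'| + |\lambda - \mu| \le CN$,
    which is~\eqref{eq:dual}.

    It follows from~\eqref{eq:dual} that
    $(G_\tau H + B_\tau K)_\tau \mapsto \inr{E}{H + \lambda K}$ is a well-defined linear
    functional, of norm at most $C|E|$, on a subspace of $(\R^{d \times d})^\Gamma$.
    Let $X$ be the element of that subspace that represents it. Then
    \[
        \sum_\tau \big( \inr{G_\tau X_\tau}{H} + \inr{B_\tau X_\tau}{K} \big)
        = \inr{E}{H} + \inr{\lambda E}{K}
    \]
    for all $H, K \in \Sym$, which is~\eqref{eq:two-conditions}. This $X$ is the unique
    solution of~\eqref{eq:two-conditions} with the least Euclidean norm. It is given by
    a pseudo-inverse, so it is a Borel function of the data. The invariance of $\lambda$
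    is clear from its definition, and that of $X$ follows from uniqueness.
\end{proof}

\section{Lipschitz maps from square-summability}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}, under the
normalization~\eqref{eq:normalized}. We will construct an odd bi-Lipschitz map
$g: \T \to \T$ and an integer $m$ such that $x \mapsto m g^{-1}(x)$ pushes $\rho\,dx$
onto a measure to which Lemma~\ref{lem:heat} applies. The preimages of the point $mz$
are then the points $g(z + \tau)$, $\tau \in \Gamma_m$.

We begin with a map whose sheets carry sufficiently many different metrics. Every
non-empty open subset of $\Sym$ contains a basis, so there are positive definite
matrices $A_1, \dots, A_q$, as close to $\Id$ as we like, such that the $A_i^{-2}$ form
a basis of $\Sym$. Fix distinct points $z_i$ in the interior of $I$, and smooth
cutoffs $\chi_i$ with disjoint supports in the interior of $I$, with $\chi_i = 1$
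near $z_i$. Define
\[
    g_*(z) = z + \sum_i \chi_i(z) (A_i - \Id)(z - z_i)
\]
on $I$, and extend it so that $g_*(z) - z$ is odd and periodic. We choose the $A_i$ so
that $|Dg_* - \Id| \le \frac 1{10}$, and we set $\gamma_* = Dg_*^T Dg_*$.

Fix $m$ so large that every coset of $\Gamma = \Gamma_m$ meets the interior of each
set $\{\chi_i = 1\}$. Then for every $z$, the matrices $\gamma_*(z+\tau)^{-1}$,
$\tau \in \Gamma$, include our basis. Consequently, there are
$\delta \in (0, \frac 1{10}]$ and $\Lambda$ with the following property. If
$z \in \T$, if $\gamma_\tau \in \Sym$ satisfy
$|\gamma_\tau - \gamma_*(z+\tau)| \le \delta$, and if $2^{-d-2} \le p_\tau \le 2^{d+1}$,
then
\begin{equation}\label{eq:spanning}
    \big( p_\tau \gamma_\tau^{-1}, \ \gamma_\tau - \gamma_*(z+\tau) \big)_{\tau \in \Gamma}
    \in \cK(\Lambda).
\end{equation}
We denote summation over the sheets by
\[
    [h](z) = \sum_{\tau \in \Gamma} h(z + \tau).
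\]

Next, we split $\rho$ into scales. Let $r_k = 2^{-k}$ and
\[
    a_k = \max_{0 \le j \le k} 2^{(j-k)/2} \omega(r_j).
\]
Then $\omega(r_k) \le a_k$ and $2^{-1/2} a_k \le a_{k+1} \le a_k$. By the hypothesis of
Theorem~\ref{thm:main}, $\sum_k a_k^2 \le 2 \sum_k \omega(r_k)^2 < \infty$.

The construction will start at a large index $k_0$, to be chosen last. From now on,
constants may depend on $d$, $\omega$, the objects fixed above and the order of a
derivative, but never on $k$ or $k_0$.

\begin{definition}
    For a given $k$, write $h = \cO(b)$ if $h$ is smooth and
    $\|D^j h\|_\infty \le C_j b\, r_k^{-j}$ for every $j \ge 0$. Say that $c$ is
    \emph{slow} if $\|c\|_\infty \le C$ and $\nabla c = \cO(a_k/r_k)$. The ordinary
    symbol $O(b)$ refers to the supremum norm only.
\end{definition}

Let $\phi$ be a smooth radial function with $\phi(\xi) = 1$ for $|\xi| \le 1$ and
$\phi(\xi) = 0$ for $|\xi| \ge 2$, and let $P_k$ be the operator that multiplies
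$e^{i \inr{\xi}{x}}$ by $\phi(r_k \xi)$. It is the convolution with a fixed Schwartz
kernel, rescaled to width $r_k$. Set
\[
    \rho_k = P_k \rho, \qquad \psi_k = \rho_{k+1} - \rho_k, \qquad u_k = \Delta^{-1} \psi_k.
\]
The frequencies of $\psi_k$ and $u_k$ lie in $\{1 \le r_k |\xi| \le 4\}$. Since
$\omega(sr) \le (1+s) \omega(r)$, the convolution of $\rho$ with a rescaled Schwartz
kernel of integral zero is $O(\omega(r_k))$, and in the same way
$\rho - \rho_k = O(\omega(r_k))$. Thus
\begin{equation}\label{eq:LP}
    \rho - \rho_k = O(a_k), \qquad \rho_k \text{ is slow}, \qquad u_k = \cO(a_k r_k^2).
\end{equation}
We take $k_0$ large enough that $a_k \le 1$ and $\frac 14 \le \rho_k \le 2$ for
$k \ge k_0$. We will need two standard estimates for slow coefficients.

\begin{lemma}\label{lem:commute}
    Fix $k \ge k_0$, and write $a = a_k$, $r = r_k$ and $P = P_{k+3}$.
    \begin{enumerate}
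        \item[(i)] If $Y$ is bounded and measurable and $\Lip(c) \le Ca/r$, then for every
            multi-index $\beta$,
            \[
                c\, \partial^\beta P Y - \partial^\beta P(cY) = O(a r^{-|\beta|} \|Y\|_\infty).
            \]
            If $c$ is slow, then $O$ may be replaced by $\cO$.
        \item[(ii)] Suppose that $c$ is slow, and that $g: \R^d \to \R^d$ is a 2-Lipschitz
            map with $Dg$ slow. If $h$ is a trigonometric polynomial with frequencies in
            $\{|\xi| \le 4/r\}$, then
            \[
                (1 - P)(c \cdot h \circ g) = \cO(a \|h\|_\infty).
            \]
    \end{enumerate}
\end{lemma}

\begin{proof}
    If $K$ is the kernel of $P$, the expression in (i) equals
    \[
        \int \partial^\beta K(z - w) (c(z) - c(w)) Y(w) \, dw,
    \]
    and this gives the first bound. Its derivative in the $i$th direction is the same
    expression for $\beta + e_i$, plus $\partial_i c \cdot \partial^\beta PY$. The second
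    bound follows by induction.

    For (ii), fix $z$. The function $w \mapsto c(z) h(g(z) + Dg(z)(w-z))$ has frequencies
    in $\{|\xi| \le 8/r\}$, so $P$ leaves it unchanged. By Bernstein's inequality
    $\|\nabla h\|_\infty \le C \|h\|_\infty / r$, it differs from $c(w) h(g(w))$ by at most
    \[
        C a \|h\|_\infty \left( \frac{|w-z|}{r} + \frac{|w-z|^2}{r^2} \right).
    \]
    Integrating against $|K(z-w)|$ gives the bound in the supremum norm. For
    derivatives, note that
    \[
        \partial_i (c \cdot h \circ g)
        = \partial_i c \cdot h \circ g + \sum_l (c\, \partial_i g_l) \cdot (\partial_l h) \circ g.
    \]
    The first term is $\cO(a \|h\|_\infty / r)$, and $1 - P$ preserves this bound. The
    other terms have the original form, with $\partial_l h$ in place of $h$. We conclude
    by induction on the order of the derivative.
\end{proof}

We now define maps $g_k$, starting from $g_{k_0} = g_*$ and setting
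$g_{k+1} = g_k + V_k$ for smooth, odd, periodic vector fields $V_k$. Let
\[
    \gamma_k = Dg_k^T Dg_k, \qquad
    p_k = \rho_k(g_k) \det Dg_k, \qquad
    \Phi_k = \big[ |\gamma_k - \gamma_*|^2 \big].
\]
Say that $g_k$ is \emph{admissible} if $\Phi_k \le \delta^2$ and $\det Dg_k > 0$
everywhere. In this case the singular values of $Dg_k$ lie in $[\frac 12, 2]$, and
$2^{-d-2} \le p_k \le 2^{d+1}$. Clearly $g_{k_0}$ is admissible.

Suppose that $g_{k_0}, \dots, g_k$ have been defined and are admissible. We drop the
index $k$, and write $A = Dg$ and $P = P_{k+3}$. Define the symmetric matrix fields
\[
    G = p\, \gamma^{-1}, \qquad B = \gamma - \gamma_*, \qquad E = (\det A)\, u(g)\, \gamma^{-1}.
\]
By~\eqref{eq:spanning}, for each $z$ we may apply Lemma~\ref{lem:algebra} to the family
$(G(z+\tau), B(z+\tau))_\tau$ and the matrix $-[E](z)$. Let $\lambda_k(z)$ be the
resulting number, and let $X(z)$ be the resulting matrix with index $\tau = 0$. By the
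invariance under permutations, $\lambda_k$ is $\Gamma$-periodic and the matrix with
index $\tau$ is $X(z + \tau)$. Hence
\begin{equation}\label{eq:X}
    \sym [GX] = -[E], \qquad \sym [BX] = -\lambda_k [E], \qquad X = O(a r^2).
\end{equation}
The field $X$ need not be continuous. We define
\begin{equation}\label{eq:V}
    V_k = \Div P(A^{-T} X),
\end{equation}
where the divergence of a matrix field is taken along its rows. Each of the fields
$M = A, G, B, E$ satisfies $M(Rz) = R M(z) R$ for our reflections $R$. By
Lemma~\ref{lem:algebra} the same is true of $X$, and so $V_k$ is odd.

Putting all derivatives on the kernel of $P$, we obtain
\begin{equation}\label{eq:V-bound}
    V_k = \cO(a_k r_k).
\end{equation}
This estimate uses admissibility, but no bounds on higher derivatives of $g_k$. Its
constants therefore do not deteriorate from one step to the next. Applying it at the
earlier steps, we find that for $j \ge 2$,
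\[
    \|D^j g_k\|_\infty \le C_j + C_j \sum_{k_0 \le i < k} a_i r_i^{1-j} \le C_j' a_k r_k^{1-j},
\]
because $a_i \le 2^{(k-i)/2} a_k$ and $a_k / r_k \ge \omega(1)$. In other words, $A$ is
slow. It follows that $\rho_k(g)$, $G$ and $B$ are slow, that $E = \cO(ar^2)$, and that
$\Lip(\lambda_k) \le Ca/r$.

The two equations in~\eqref{eq:X} have the following consequences.

\begin{lemma}\label{lem:step}
    Suppose that $g_{k_0}, \dots, g_k$ are admissible, and let $c_k = \lambda_k \det Dg_k$.
    There is a $\Gamma$-periodic vector field $W_k = \cO(a_k^2 r_k)$ such that
    \begin{align}
        [p_{k+1}] - [p_k] &= \Div W_k, \label{eq:mass} \\
        \Phi_{k+1} - \Phi_k &= -4 [c_k \psi_k(g_k)] + O(a_k^2). \label{eq:distortion}
    \end{align}
\end{lemma}

\begin{proof}
    We will use Piola's identity in two forms. For a smooth map $g$, function $h$ and
    vector fields $U$ and $V$,
    \begin{align*}
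        (\Div U)(g) \det Dg &= \Div\big( \adj(Dg)\, U(g) \big), \\
        \frac{d}{ds} \Big( h(g + sV) \det D(g + sV) \Big)
        &= \Div\big( h(g + sV) \adj(D(g+sV))\, V \big).
    \end{align*}
    Since $\rho_{k+1} = \rho_k + \Delta u$, they show that $p_{k+1} - p_k$ is the
    divergence of
    \[
        \int_0^1 \rho_k(g + sV) \adj(A + sDV)\, V \, ds + \adj(A + DV)\, (\nabla u)(g + V).
    \]
    By~\eqref{eq:LP} and~\eqref{eq:V-bound}, this vector field equals
    \[
        p A^{-1} V + \adj(A)\, (\nabla u)(g) + \cO(a^2 r).
    \]
    Now $p A^{-1}$ is slow and $p A^{-1} A^{-T} = G$, so Lemma~\ref{lem:commute}(i) gives
    \[
        p A^{-1} V = \Div P(GX) + \cO(a^2 r).
    \]
    Since $(\det A) \gamma^{-1}$ is slow, we also have
    \begin{equation}\label{eq:source}
        \adj(A)\, (\nabla u)(g) = (\det A) \gamma^{-1} \nabla (u \circ g) = \Div E + \cO(a^2 r).
    \end{equation}
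    Altogether,
    \[
        p_{k+1} - p_k = \Div\Div\big( P(GX) + E \big) + \Div \cO(a^2 r).
    \]
    The operator $\Div\Div$ sees only the symmetric part of a matrix field, and $P$
    commutes with translations. Summing over the sheets and using~\eqref{eq:X}, we get
    \[
        [p_{k+1}] - [p_k] = \Div \big[ \Div (E - PE) + \cO(a^2 r) \big].
    \]
    By Lemma~\ref{lem:commute}(ii),
    \begin{equation}\label{eq:reproduce}
        E - PE = \cO(a^2 r^2),
    \end{equation}
    and~\eqref{eq:mass} follows.

    For~\eqref{eq:distortion}, note that
    $\gamma_{k+1} = \gamma + 2 \sym(A^T DV) + O(a^2)$. Hence
    \begin{align*}
        |\gamma_{k+1} - \gamma_*|^2 - |B|^2
        &= 4 \sum_{i,l} (B A^T)_{li}\, \partial_l V_i + O(a^2) \\
        &= 4 \Div\Div P(BX) + O(a^2),
    \end{align*}
    where the second line comes from~\eqref{eq:V} and Lemma~\ref{lem:commute}(i). Sum over
    the sheets, use~\eqref{eq:X}, and apply Lemma~\ref{lem:commute}(i) to the Lipschitz
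    function $\lambda_k$. This gives
    \begin{align*}
        \Phi_{k+1} - \Phi_k
        &= -4 \Div\Div P(\lambda_k [E]) + O(a^2) \\
        &= -4 \lambda_k [\Div\Div PE] + O(a^2).
    \end{align*}
    Finally,~\eqref{eq:reproduce},~\eqref{eq:source} and Piola's identity imply that
    $\Div\Div PE = \psi_k(g) \det A + O(a^2)$.
\end{proof}

The main term in~\eqref{eq:distortion} has size $a_k$, which need not be summable.
However, it involves $\psi_k$ itself, rather than a singular integral of $\psi_k$. Since
$\sum_k \psi_k$ telescopes, we can sum by parts.

\begin{lemma}\label{lem:admissible}
    If $k_0$ is sufficiently large, then $g_k$ is admissible for every $k \ge k_0$.
\end{lemma}

\begin{proof}
    Suppose that $g_{k_0}, \dots, g_n$ are admissible, so that $g_{n+1}$ is defined.
    By~\eqref{eq:LP} and~\eqref{eq:V-bound}, the fields $A$, $G$ and $B$ change by $O(a_k)$
    between step $k$ and step $k+1$. Since the function $\lambda$ of
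    Lemma~\ref{lem:algebra} is bounded and Lipschitz, we have $c_k = O(1)$ for $k \le n$ and
    $c_{k+1} - c_k = O(a_k)$ for $k < n$.

    Fix $z$, and set $x = g_{n+1}(z)$ and $t_k = \rho(x) - \rho_k(x)$; recall that
    $|t_k| \le C a_k$. For $k \le n$,~\eqref{eq:V-bound} gives $|g_k(z) - x| \le C a_k r_k$.
    Since $\|\nabla \psi_k\|_\infty \le C a_k / r_k$, it follows that
    \[
        \psi_k(g_k(z)) = \psi_k(x) + O(a_k^2) = t_k - t_{k+1} + O(a_k^2).
    \]
    With every $c_k$ evaluated at $z$,
    \[
        \sum_{k=k_0}^n c_k (t_k - t_{k+1})
        = c_{k_0} t_{k_0} - c_n t_{n+1} + \sum_{k=k_0}^{n-1} (c_{k+1} - c_k) t_{k+1}.
    \]
    We apply this at each point of a coset of $\Gamma$. Since $\Phi_{k_0} = 0$,
    summing~\eqref{eq:distortion} over $k$ yields
    \[
        \Phi_{n+1} \le C \Big( a_{k_0} + \sum_{k \ge k_0} a_k^2 \Big),
    \]
    where $C$ depends on neither $n$ nor $k_0$. For large $k_0$, this is at most $\delta^2$.
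    For large $k_0$ we also have $|DV_n| \le C a_{k_0} < \frac 12$. The singular values
    of $Dg_n$ are at least $\frac 12$, and so $\det Dg_{n+1} > 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Fix $k_0$ as in Lemma~\ref{lem:admissible}. Each $g_k$ is a local diffeomorphism of
    $\R^d$ that differs from the identity by a periodic map. It is therefore proper, and
    hence a diffeomorphism. By admissibility, $g_k$ and $g_k^{-1}$ are 2-Lipschitz.
    By~\eqref{eq:V-bound}, they converge uniformly to an odd bi-Lipschitz map $g$ and its
    inverse. All of these maps descend to $\T$.

    The map $g_k^{-1}$ pushes $\rho_k\,dx$ onto $p_k\,dx$. By~\eqref{eq:cover},
    $m g_k^{-1}$ pushes $\rho_k\,dx$ onto $\sigma_k\,dx$, where
    $\sigma_k(mz) = m^{-d} [p_k](z) \ge 2^{-d-2}$. By~\eqref{eq:mass},
    $\sigma_{k+1} - \sigma_k$ is the divergence of a vector field on $\T$ that is
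    $\cO(a_k^2 r_k)$. In particular, $\sigma_k$ converges uniformly to a continuous,
    positive, even function $\sigma$, and $(m g^{-1})_\# (\rho\,dx) = \sigma\,dx$.
    By~\eqref{eq:one-scale},
    \[
        \int_0^1 \|D^2 e^{t\Delta} \sigma\|_\infty \, dt
        \le \|D^2 \sigma_{k_0}\|_\infty + C \sum_{k \ge k_0} a_k^2 < \infty.
    \]
    Composing $m g^{-1}$ with the map from Lemma~\ref{lem:heat}, we obtain an odd Lipschitz
    map pushing $\rho\,dx$ onto $dx$. As we saw in Section~\ref{sec:heat}, this is enough.
\end{proof}

\section{On the sharpness of the exponent}\label{sec:sharp}

We now prove Theorem~\ref{thm:sharp}, and we assume its hypothesis on $\omega$
throughout this section. We first describe a Lipschitz solution of~\eqref{eq:push} over
a small ball. For this we use a result of Dymond, Kalu\v{z}a and
Kopeck\'a~\cite[Section 2]{DKK}, which can also be derived from the work of Bonk and
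Kleiner~\cite{BonkKleiner}.

\begin{theorem}\label{thm:regular}
    Let $f: I \to \R^d$ be Lipschitz, and suppose that there is a constant $C$ such that
    $|f^{-1}(B)| \le C|B|$ for every ball $B$. Then every non-empty open subset of $I$
    contains a ball on which $f$ is bi-Lipschitz.
\end{theorem}

The following consequence is essentially contained in~\cite{DKK} as well.

\begin{lemma}\label{lem:sheets}
    Suppose that $\rho$ is continuous and positive, and that~\eqref{eq:push} has a
    Lipschitz solution for the density $\rho / \int \rho$. Then there are an open ball
    $Q \subset I$ with rational center and radius, Lipschitz maps
    $h_1, \dots, h_N: Q \to \R^d$, and signs $\epsilon_i = \pm 1$, such that
    $h_i(Q) \subset I \setminus Q$ for $i \ge 2$, and
    \begin{equation}\label{eq:sheets}
        \rho = \epsilon_1 \det Dh_1 + \sum_{i=2}^N \epsilon_i\, \rho(h_i) \det Dh_i
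        \qquad \text{a.e.\ on } Q.
    \end{equation}
\end{lemma}

\begin{proof}
    After a dilation, we have a Lipschitz map $f$ that pushes $\rho\,dx$ onto Lebesgue
    measure on the cube $f(I)$. Since $\min \rho > 0$, Theorem~\ref{thm:regular} applies to
    $f$. Consider open balls $T$ for which there are $N$ disjoint open sets $U_1, \dots, U_N$
    in the interior of $I$, on each of which $f$ is a bi-Lipschitz map onto $T$. By
    Theorem~\ref{thm:regular} and invariance of domain, there is such a ball with $N = 1$.
    Comparing masses shows that $N \le \Lip(f)^d / \min \rho$, so we may take $N$ maximal.

    We claim that $f^{-1}(T) = \bigcup_i U_i$. Since $f: U_i \to T$ is a homeomorphism, no
    point of $\partial U_i$ is mapped into $T$. Therefore $f^{-1}(T) \setminus \bigcup_i U_i$
    is relatively open in $I$. If it were non-empty, Theorem~\ref{thm:regular} would give
    $N + 1$ sheets over a smaller ball.

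    Take $Q \subset U_1$, and set $h_1 = f$ and $h_i = (f|_{U_i})^{-1} \circ f$ for
    $i \ge 2$. For every Borel set $A \subset Q$,
    \[
        |h_1(A)| = \int_A \rho \, dx + \sum_{i=2}^N \int_{h_i(A)} \rho \, dx.
    \]
    The Jacobian of a bi-Lipschitz map on a ball has almost everywhere constant sign,
    so~\eqref{eq:sheets} follows from the area formula.
\end{proof}

Next, we construct small perturbations that destroy any identity of the
form~\eqref{eq:sheets}. The exponent two appears because an oscillation of amplitude $b$
forces a gain of order $b^2$ in the energy of $(h_1, \dots, h_N)$ along some line.

\begin{lemma}\label{lem:stretch}
    Let $Q \subset I$ be an open ball, and let $N, L \ge 1$ and $\eta > 0$. There are a
    function $w \in C_c^\infty(Q)$ with $\|w\|_{C^\omega} \le \eta$ and a number
    $\kappa > 0$ such that
    \begin{equation}\label{eq:stretch}
        \Big\| w + \theta_0 - \sum_{i=1}^N \theta_i \det Dh_i \Big\|_{L^\infty(Q)} > \kappa
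    \end{equation}
    for every $L$-Lipschitz map $H = (h_1, \dots, h_N): Q \to \R^{dN}$ and all
    $L$-Lipschitz functions $\theta_0, \dots, \theta_N: Q \to [-L, L]$.
\end{lemma}

\begin{proof}
    Use coordinates $x = (s, y) \in \R \times \R^{d-1}$ with the origin at the center of $Q$.
    For $j \ge 2$, let $q_j$ be the power of two in $[j^3, 2j^3)$. Define three sequences of
    lengths by $R_2 = 1$ and
    \[
        \ell_j = R_j / q_j, \qquad r_j = \ell_j / q_j, \qquad R_{j+1} = r_j / q_j.
    \]
    (These $r_j$ are unrelated to those of Section~\ref{sec:main}.) We have
    $\log(r_j / r_{j+1}) \le C \log j$ and $\log\log(1/r_j) \ge \log j$, and so
    \[
        \int_{r_{j+1}}^{r_j} \frac{\omega(t)^2}{t \log\log(1/t)} \, dt \le C \omega(r_j)^2.
    \]
    Hence $\sum_j \omega(r_j)^2 = \infty$.

    Fix $J$ so large that the cylinder $[0, R_J] \times \{|y| \le R_J\}$ lies in
    $\frac 12 Q$, and $\sum_{j \ge J} (\sqrt d + 1) \ell_j \le R_J$. For a larger integer
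    $J'$, let
    \[
        \cJ = \{ j : J \le j \le J', \ \omega(r_j) \ge 1/j \}.
    \]
    For $j \in \cJ$, let $b_j$ be the power of two in $(\frac 12 \omega(r_j), \omega(r_j)]$.
    The $b_j$ are non-increasing, and $\sum_{j \in \cJ} b_j^2 \to \infty$ as
    $J' \to \infty$. In the rest of the proof, constants may depend on $d$, $\omega$, $Q$,
    $N$, $L$ and $\eta$, but not on $j$, $J'$ or $\kappa$.

    \emph{The perturbation.} Let $\chi_j: \R^{d-1} \to [0,1]$ be a smooth function that
    equals one within distance $r_j$ of the lattice $\ell_j \Z^{d-1}$, vanishes beyond distance
    $2r_j$, and satisfies $|\nabla \chi_j| \le C / r_j$. With all indices restricted to $\cJ$,
    define
    \[
        w_n(s,y) = \sum_{j \le n} b_j \sin(\pi s / r_j)\, \chi_j(y)
        \prod_{\substack{j < i \le n \\ b_i = b_j}} (1 - \chi_i(y)).
    \]
    Thus each oscillation overwrites the earlier ones of the same amplitude. More precisely,
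    group the terms according to the value of $b_j$. When an index $n \in \cJ$ is added, the
    sum $U$ of its group is replaced by $(1 - \chi_n) U + \chi_n b_n \sin(\pi s / r_n)$, and
    the other groups do not change. It follows that the group of amplitude $b$ always has a
    sum bounded by $b$, and that adding the index $n$ increases its Lipschitz constant by at
    most $C b_n / r_n$. Summing over the groups,
    \begin{equation}\label{eq:w}
        \|w_{J'} - w_n\|_\infty \le 4 \max_{j > n} b_j,
        \qquad
        \Lip(w_n) \le C \sum_{j \le n} \frac{b_j}{r_j} \le \frac{C}{r_n}.
    \end{equation}
    For $n \in \cJ$, the terms with $j < n$ in the last sum contribute at most
    $C/(n r_n) \le C \omega(r_n) / r_n$. Hence $\Lip(w_n) \le C \omega(r_n)/r_n$ for these $n$.

    Given $t > 0$, let $n$ be the largest element of $\cJ$ with $r_n \ge t$ (or take
    $n = J - 1$ and $w_n = 0$, if there is none). By concavity, $\Lip(w_n) \le C \omega(t)/t$,
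    while $\|w_{J'} - w_n\|_\infty \le 4 \omega(t)$. This shows that
    $\|w_{J'}\|_{C^\omega} \le C$. Fix $\zeta \in C_c^\infty(Q)$ with $\zeta = 1$ on
    $\frac 12 Q$, and set $w = \eta' \zeta w_{J'}$. For some $\eta' > 0$ that does not depend
    on $J'$, we have $\|w\|_{C^\omega} \le \eta$.

    \emph{The gain at one scale.} Suppose that~\eqref{eq:stretch} fails for some $H$ and
    $\theta_i$. For $j \ge J$ and $|y| \le R_J$, let $H_j(\cdot, y)$ be the piecewise affine
    function on $[0, R_J]$ that interpolates $H(\cdot, y)$ at the multiples of $R_j$, and let
    \[
        \cE_j(y) = \frac{1}{R_J} \int_0^{R_J} |\partial_s H_j(s,y)|^2 \, ds \le L^2.
    \]
    The partitions are nested, so $D_j = \partial_s H_{j+1} - \partial_s H_j$ is orthogonal to
    $\partial_s H_j$ on each line. Therefore
    \begin{equation}\label{eq:martingale}
        \cE_{j+1}(y) - \cE_j(y) = \frac{1}{R_J} \int_0^{R_J} |D_j(s,y)|^2 \, ds.
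    \end{equation}
    Since $H$ is $L$-Lipschitz, we also have
    \begin{equation}\label{eq:nearby}
        |\partial_s H_j(s,y) - \partial_s H_j(s,y')| \le \frac{2L |y - y'|}{R_j}.
    \end{equation}
    We claim that if $j \in \cJ$, and $y_* \in \ell_j \Z^{d-1}$ satisfies
    $|y_*| + r_j \le R_J$, then
    \begin{equation}\label{eq:gain}
        b_j^2 \le C \max_{|y - y_*| \le r_j} \big( \cE_{j+1}(y) - \cE_j(y) \big)
        + \frac{C}{j^2} + C \kappa^2.
    \end{equation}

    Write $r = r_j$, and cut the tube $[0, R_J] \times \{|y - y_*| \le r\}$ into cells of
    length $2r$. Let $Z = [s_0, s_0 + 2r] \times \{|y - y_*| \le r\}$ be one of them, and let
    $x_0 = (s_0 + r/2, y_*)$. Take a smooth probability density $\beta$ supported in
    $B(x_0, r/4)$, with $\beta \le C r^{-d}$ and $|\nabla \beta| \le C r^{-d-1}$. For any
    function $F$, write $\tilde F(x) = F(x + r e_1)$.

    On $Z$ we have $\chi_j = 1$, and so $w_j = b_j \sin(\pi s / r) + w_n$ there for some
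    $n < j$. By~\eqref{eq:w}, $|w_n - \tilde w_n| \le C/j$. The functions $w_{J'}$ and $w_j$
    are bounded, and they agree outside the supports of the $\chi_i$ with $i > j$. These
    supports cover a proportion of $Z$ that is at most $C \sum_{i > j} q_i^{-1} \le C/j$.
    Finally, $\sin(\pi s / r) \ge \frac 12$ on the support of $\beta$, and it changes sign
    under translation by $r e_1$. Hence
    \begin{equation}\label{eq:lower}
        \int \beta\, (w - \tilde w) \, dx \ge \eta' b_j - \frac Cj.
    \end{equation}

    On the other hand, for Lipschitz maps $h, \tilde h$ and any constant $v \in \R^d$,
    Piola's identity gives
    \[
        \det D\tilde h - \det Dh
        = \Div \int_0^1 \adj\big( (1-t) Dh + t D\tilde h \big) (\tilde h - h - v) \, dt
    \]
    in the sense of distributions. The $\theta_i$ vary by at most $Cr \le C/j$ on $Z$.
    Since~\eqref{eq:stretch} fails, it follows that for any constant $v \in \R^{dN}$,
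    \begin{equation}\label{eq:upper}
        \int \beta\, (w - \tilde w) \, dx
        \le 2\kappa + \frac Cj + C \int |\nabla \beta| \, |\tilde H - H - v| \, dx.
    \end{equation}
    Take $v = r\, \partial_s H_j(x_0)$. Since $2r$ divides $R_j$, the function
    $\partial_s H_j$ does not depend on $s$ inside $Z$. Using~\eqref{eq:nearby} and
    $|H - H_{j+1}| \le L R_{j+1}$, we find that for $(s,y)$ in the support of $\beta$,
    \[
        |\tilde H - H - v|(s,y)
        \le \int_{s_0}^{s_0 + 2r} |D_j(s', y)| \, ds' + 2 L R_{j+1} + \frac{2 L r^2}{R_j}.
    \]
    The last two terms are at most $Cr/j$. Combining this with~\eqref{eq:lower}
    and~\eqref{eq:upper} gives
    \[
        b_j \le \frac{C}{|Z|} \int_Z |D_j| \, dx + \frac Cj + C\kappa.
    \]
    Now average over the cells, and apply the Cauchy--Schwarz inequality
    and~\eqref{eq:martingale}. This proves~\eqref{eq:gain}.

    \emph{Adding up the gains.} Set $y_J = 0$, and define $y_{j+1}$ from $y_j$ as follows.
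    If $j \notin \cJ$, let $y_{j+1} = y_j$; then $\cE_{j+1}(y_{j+1}) \ge \cE_j(y_j)$. If
    $j \in \cJ$, let $y_*$ be a point of $\ell_j \Z^{d-1}$ nearest to $y_j$, and let $y_{j+1}$
    attain the maximum in~\eqref{eq:gain}. This step involves only points within distance
    $(\sqrt d + 1) \ell_j$ of $y_j$, so by the choice of $J$ we never leave the cylinder.
    By~\eqref{eq:nearby}, $\cE_j(y_{j+1}) \ge \cE_j(y_j) - C / q_j$. Therefore, for some
    constant $c > 0$ and all $j \in \cJ$,
    \[
        \cE_{j+1}(y_{j+1}) \ge \cE_j(y_j) + c\, b_j^2 - \frac{C}{j^2} - C \kappa^2.
    \]
    Summing over $j$,
    \[
        L^2 \ge c \sum_{j \in \cJ} b_j^2 - C - C J' \kappa^2.
    \]
    If $J'$ is large and $\kappa = 1/J'$, this is a contradiction.
\end{proof}

As in~\cite{DKK}, a category argument lets us treat one ball at a time, without
disturbing the density on the other sheets.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
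    Let $\mathcal{X}$ be the closure of $C^\infty(I)$ in $C^\omega$. For a rational ball
    $Q \subset I$ and integers $N, L \ge 1$, let $\mathcal{A}(Q, N, L)$ be the set of
    $\rho \in \mathcal{X}$ that satisfy~\eqref{eq:sheets} for some signs and some
    $L$-Lipschitz map $(h_1, \dots, h_N)$ with $h_i(Q) \subset I \setminus Q$ for $i \ge 2$.
    We claim that this set is nowhere dense in $\mathcal{X}$.

    Let $\rho_0 \in C^\infty(I)$ and $\eta > 0$. Choose $L' \ge L$ so that for all maps and
    signs as above, the functions
    \[
        \theta_0 = \rho_0, \qquad \theta_1 = \epsilon_1, \qquad
        \theta_i = \epsilon_i\, \rho_0(h_i) \quad (i \ge 2)
    \]
    are $L'$-Lipschitz and bounded by $L'$. Let $w$ and $\kappa$ be given by
    Lemma~\ref{lem:stretch} for $Q$, $N$, $L'$ and $\eta$. Since $w$ is supported in $Q$, we
    have $w(h_i) = 0$ for $i \ge 2$. If $\rho \in \mathcal{A}(Q,N,L)$,
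    then~\eqref{eq:sheets} and~\eqref{eq:stretch} therefore imply that
    \[
        \kappa < (1 + N L^d) \|\rho - \rho_0 - w\|_\infty.
    \]
    So a neighborhood of $\rho_0 + w$ is disjoint from $\mathcal{A}(Q,N,L)$. Since smooth
    functions are dense in $\mathcal{X}$ and $\eta$ is arbitrary, the claim follows.

    The positive functions form a non-empty open subset of $\mathcal{X}$. By Baire's theorem,
    one of them belongs to none of the sets $\mathcal{A}(Q,N,L)$. By
    Lemma~\ref{lem:sheets}, its normalization is the required density.
\end{proof}

Theorems~\ref{thm:main} and~\ref{thm:sharp} do not give a necessary and sufficient
condition for every modulus. For example, neither applies to
$\omega(t) = (\log \frac 1t \cdot \log\log \frac 1t)^{-1/2}$. The iterated logarithm in
Theorem~\ref{thm:sharp} appears because the $j$th gain in Lemma~\ref{lem:stretch} uses
about $\log j$ dyadic scales, and we do not know whether this loss can be avoided.
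Finally, our positive result concerns maps with several sheets.
Lemma~\ref{lem:algebra} needs at least $d(d+1)/2$ of them, so the proof does not
produce a homeomorphism.

\end{document}
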